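\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Eq}{\mathbb{E}_q}
\newcommand{\EST}{\mathbb{E}_{\mathrm{ST}}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
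\DeclareMathOperator*{\Res}{Res}

\title{Non-vanishing of Central Values of Standard L-functions on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the degree 7 standard $L$-functions of generic cusp forms on the exceptional group $G_2$, in a family with a fixed, sufficiently regular discrete series at infinity and growing depth at one prime. We prove unconditionally that a harmonic proportion of at least $37/64-\ve$ of the central values are non-zero. We also evaluate the first two moments of the central values and show that the low-lying zeros have symplectic symmetry. The twisted second moment has an off-diagonal main term, which we recover from the functional equation without evaluating any Kloosterman sum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An automorphic $L$-function is expected to vanish at the central point only rarely, unless its root number forces it to. In a family with symplectic symmetry, the conjectures of N. Katz and P. Sarnak \cite{KS} predict that almost all central values are non-zero. Unconditionally, one aims for a positive proportion. This was achieved by H. Iwaniec and Sarnak \cite{IS} for holomorphic newforms, by K. Soundararajan \cite{So} for quadratic characters, with proportion $7/8$, and by V. Blomer \cite{Bl08} and R. Khan \cite{Kh} for symmetric squares, the latter with proportion $19/27$. Each proof needs the second moment twisted by Hecke eigenvalues, with index as large as a power of the conductor.

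Such moments are harder to obtain in higher rank. B. Huang, S. Liu and Z. Xu \cite{HLX} found a positive harmonic proportion of non-zero central values on $\mathrm{GL}_3$. On $\mathrm{GSp}_4$, E. Kowalski, A. Saha and J. Tsimerman \cite{KST} studied weighted low-lying zeros, and Blomer \cite{Bl19} evaluated two moments of spinor $L$-functions. For the degree 5 standard $L$-function there is a second moment bound of F. Comtat, D. Lesesvre and S. H. Man \cite{CLM}, and an asymptotic formula for a mixed moment due to Blomer and S. Das \cite{BD}.

Much less is known for exceptional groups. For $G_2$, the standard $L$-function has an integral representation due to D. Ginzburg \cite{Gi}, and its functional equation follows from the transfer to $\mathrm{GL}_7$ \cite{GRS,HKT,GS2}. Statistics of Hecke eigenvalues in families on $G_2$ are treated in \cite{ST,KWY}. The general work of S. W. Shin and N. Templier \cite{ST} also covers low-lying zeros, under hypotheses on functoriality, for test functions of small unspecified support. Non-trivial bounds for local Kloosterman sums on $G_2$ were proved recently in \cite{CLYY}. To our knowledge, however, no moment of central values has been evaluated, and no positive proportion of non-vanishing has been proved, in a full family of cusp forms on an exceptional group. In this article we do both for $G_2$.

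Let $G$ be the split group of type $G_2$ over $\bQ$, with maximal unipotent subgroup $U$ and standard generic character $\psi$. The Whittaker function of a cusp form $\varphi$ is
\begin{equation}
W_\varphi(g)=\int_{U(\bQ)\backslash U(\bA)}\varphi(ug)\overline{\psi(u)}\,du .
\end{equation}
The generic discrete series $\sigma$ of $G(\bR)$ are indexed by integers $0<k_1<k_2$. With $k_3=k_1+k_2$, the infinitesimal character of $\sigma$ has eigenvalues $0,\pm k_1,\pm k_2,\pm k_3$ in the 7-dimensional representation. We say that $\sigma$ is \emph{sufficiently regular} if $\min(k_1,k_2-k_1)$ is sufficiently large.

Fix $\sigma$ and a prime $p\ge7$, and let $q\to\infty$ through even powers of $p$. In section \ref{sec2} we define a finite-dimensional space $\cV_q=\bigoplus_\pi\cV_q(\pi)$ of cusp forms. The representations $\pi$ occurring in it have $\pi_\infty\cong\sigma$, are unramified at all primes $\ell\ne p$, and contain a prescribed character of the principal congruence subgroup of level $q/p$. Let $B_\pi$ be an orthonormal basis of $\cV_q(\pi)$. The harmonic weight of $\pi$ is
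\begin{equation}\label{weight}
\omega_\pi=\sum_{\varphi\in B_\pi}|W_\varphi(1)|^2\Big/\sum_{\pi'}\sum_{\varphi\in B_{\pi'}}|W_\varphi(1)|^2 .
\end{equation}
We shall see that the denominator is non-zero for large $q$. Our family is $\cF_q=\{\pi:\omega_\pi>0\}$, and $\sum_{\pi\in\cF_q}\omega_\pi=1$. For $\pi\in\cF_q$ the standard $L$-function $L(s,\pi)$ is entire, of degree 7, conductor $q^6$ and root number $1$.

Our main result says that more than half of its central values are non-zero.

\begin{theorem}\label{thm1}
Let $\ve>0$, and let $\sigma$ be sufficiently regular in terms of $\ve$. Then
\begin{equation}
\liminf_{q\to\infty}\sum_{\substack{\pi\in\cF_q\\ L(1/2,\pi)\ne0}}\omega_\pi\ \ge\ \frac{37}{64}-\ve .
\end{equation}
\end{theorem}

\begin{remark}
The constant is $1-(1+\Delta)^{-3}$ with $\Delta=1/3$, where the mollifier has length $(\text{conductor})^{\Delta/2}$. The proportions in \cite{So} and \cite{Kh} are the values of the same function at $\Delta=1$ and $\Delta=1/2$.
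\end{remark}

The proof rests on formulas for the twisted first and second moments (Lemma \ref{twisted}). Without the twist they read as follows.

\begin{theorem}\label{thm2}
Let $A>0$, and let $\sigma$ be sufficiently regular in terms of $A$. Then
\begin{align}
\sum_{\pi\in\cF_q}\omega_\pi L(1/2,\pi)&=P_1(\log q)+O(q^{-A}),\\
\sum_{\pi\in\cF_q}\omega_\pi L(1/2,\pi)^2&=P_3(\log q)+O(q^{-A}).
\end{align}
Here $P_1$ and $P_3$ are polynomials of degrees $1$ and $3$ depending only on $p$ and $\sigma$. Their leading coefficients are $3(1+p^{-1/2})$ and $9(1-p^{-1})(1+p^{-1/2})^2$.
\end{theorem}

\begin{remark}
These degrees are the ones predicted for a symplectic family in \cite{CFKRS}.
\end{remark}

The symmetry type is also visible in the zeros. Write the non-trivial zeros of $L(s,\pi)$ as $\frac12+i\gamma_\pi$, where $\gamma_\pi$ need not be real.

\begin{theorem}\label{thm3}
Let $\Phi$ be an even Schwartz function such that $\hat\Phi$ has compact support in $(-1,1)$, and let $\sigma$ be sufficiently regular in terms of this support. Then
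\begin{equation}
\lim_{q\to\infty}\sum_{\pi\in\cF_q}\omega_\pi\sum_{\gamma_\pi}\Phi\Big(\frac{\gamma_\pi}{2\pi}\log q^6\Big)=\hat\Phi(0)-\frac{\Phi(0)}2 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $\ve>0$, and let $\sigma$ be sufficiently regular in terms of $\ve$.
\begin{enumerate}
\item For large $q$, at least $q^{3/2-\ve}$ representations $\pi\in\cF_q$ satisfy $L(1/2,\pi)\ne0$.
\item Under the Riemann Hypothesis for the functions $L(s,\pi)$, Theorem \ref{thm1} holds with $3/4$ in place of $37/64$.
\end{enumerate}
\end{corollary}

The main difficulty is the off-diagonal part of the twisted second moment, which is as large as the diagonal. In the range we need, it comes from a single Weyl element. We show that its contribution to a product of two smooth sums depends only on the \emph{product} of their lengths. On the other hand, the functional equation allows us to reflect either length separately. These two properties together determine the off-diagonal term from the diagonal one.

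Section \ref{sec2} defines the family and collects the facts we need about its $L$-functions. Section \ref{sec3} contains a Petersson formula for the family and the statement about lengths just mentioned. In section \ref{sec4} we carry out the reflection argument and prove Theorems \ref{thm1}--\ref{thm3}. Section \ref{sec5} contains the proof of Corollary \ref{cor} and comments on the limits of the method.

Throughout, $q$ is large and $\ell$ denotes a prime different from $p$. Exponents written $O(1)$ are absolute. Other implied constants may depend on all fixed data, but not on $q$. A quantity is \emph{negligible} if it is $O(q^{-A})$ for any prescribed $A$, once $\sigma$ is sufficiently regular in terms of $A$ and of the small parameter $\delta$ in the statement at hand.

\section{The Family and Its Standard L-functions}\label{sec2}

\subsection{The Group}
Let $T$ be the split maximal torus, and let $\alpha$ (short) and $\beta$ (long) be the simple roots. We realize $G\subset\mathrm{GL}_7$ over $\bZ$ with a basis $e_1,\dots,e_7$ of weights
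\begin{equation}
2\alpha+\beta,\quad\alpha+\beta,\quad\alpha,\quad0,\quad-\alpha,\quad-\alpha-\beta,\quad-2\alpha-\beta .
\end{equation}
Then $U$ is upper triangular. The invariant quadratic form pairs $e_a$ with $e_{8-a}$ and is non-degenerate over $\bZ_p$, as is the trace form on the Lie algebra $\mathfrak g$. We write $\|g\|$ for the Euclidean norm of a real matrix.

Let $x_\alpha,x_\beta:U\to\mathbb G_a$ be the simple root coordinates. The entries $u_{23}$ and $u_{56}$ of $u\in U$ equal $\pm x_\beta(u)$. We take $\psi(u)=\psi_0(x_\alpha(u)+x_\beta(u))$, where $\psi_0$ is the standard character of $\bQ\backslash\bA$. Measures are normalized so that $U(\bQ)\backslash U(\bA)$ and the groups of integral points at finite places have volume $1$.

The highest root $\theta=3\alpha+2\beta$ is orthogonal to $\alpha$, and its subgroup $\mathrm{SL}_2$ commutes with the root group $U_\alpha$. We have $U=U_\alpha\ltimes N$, where $N$ is the Heisenberg group formed by the other five positive roots. Put
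\begin{equation}
t(x)=\theta^\vee(x)=\diag(x,x,1,1,1,x^{-1},x^{-1}),
\end{equation}
and let $w(c)$ be the element $\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$ of this $\mathrm{SL}_2$. Then
\begin{equation}\label{homog}
t(x)\,w(c)\,t(y)^{-1}=w\Big(\frac c{xy}\Big).
\end{equation}
Conjugation by $t(x)$ fixes $x_\alpha$, multiplies $x_\beta$ by $x$, and scales the Haar measures of both $U$ and $N$ by $|x|^6$.

\subsection{The Local Conditions}
At the real place we use two facts. First, for every $B$, the $K$-finite matrix coefficients of a sufficiently regular discrete series satisfy
\begin{equation}\label{decay}
\langle\sigma(g)v,v'\rangle\ll\|g\|^{-B},
\end{equation}
by \cite{TV,Mi}. In particular $\sigma$ is integrable. Second, there is a $K$-finite unit vector $v$ with
\begin{equation}\label{generic}
\int_{U(\bR)}\langle\sigma(u)v,v\rangle\overline{\psi(u)}\,du\ne0 .
\end{equation}
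Indeed, $\sigma$ embeds in $L^2(U(\bR)\backslash G(\bR),\psi)$ \cite[Chapter 15]{Wa2}. So the conjugate $f$ of a non-zero $K$-finite coefficient acts non-trivially on this space, and its kernel $\int f(x^{-1}uy)\psi(u)\,du$ is not identically zero. The kernel is real analytic, so one of its derivatives at $(1,1)$ is non-zero. Polarization then gives \eqref{generic}. We fix such a vector $v$.

At $p$, let $K(p^j)\subset G(\bZ_p)$ be the principal congruence subgroup of level $p^j$. Put $X_0=\diag(3,2,\dots,-3)\in\mathfrak g(\bZ_p)$. Every root takes a value in $\{\pm1,\dots,\pm5\}\subset\bZ_p^\times$ on $X_0$. Let $X_-\in\mathfrak g_{-\alpha}(\bZ_p)+\mathfrak g_{-\beta}(\bZ_p)$ be the element with $\tr(X_-(u-1))=x_\alpha(u)+x_\beta(u)$ for $u\in U$, and put $X=X_0+X_-$. With $d=\diag(q^{-3},q^{-2},\dots,q^3)\in T(\bQ_p)$, we define
\begin{equation}
J=dK(q/p)d^{-1},\qquad \varrho(dkd^{-1})=\psi_{0,p}\Big(\frac{\tr(X(k-1))}q\Big).
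\end{equation}
Then $\varrho$ is a character of $J$. It is trivial on $dK(q)d^{-1}$ and agrees with $\psi$ on $U\cap J$. Conjugated congruence subgroups of this kind go back to F. Rodier \cite{Rod}. They were used in the Kuznetsov formula for $\mathrm{GL}_n$ by E. Assing and Blomer \cite{AB}.

\begin{lemma}\label{local}
\begin{enumerate}
\item Every $g\in J$ satisfies $g_{ab}\in q^{a-b+1}p^{-1}\bZ_p$ for $a>b$, and $g_{71}\in q^8p^{-2}\bZ_p$.
\item An irreducible smooth representation of $G(\bQ_p)$ containing $(J,\varrho)$ is a subquotient of a principal series induced from a character $\chi$ such that $\chi\circ\gamma^\vee$ has conductor $q$ for every root $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g=dkd^{-1}$, then $g_{ab}=q^{a-b}k_{ab}$. The first column of $k$ is isotropic and congruent to $e_1$ modulo $q/p$. Hence $(q/p)^2$ divides $k_{71}$, and (1) follows.

For (2), conjugate by $d^{-1}$. The group $K(\sqrt q)/K(q)\cong\mathfrak g(\bZ/\sqrt q\,\bZ)$ is abelian. So there is a non-zero vector on which $K(\sqrt q)$ acts by $k\mapsto\psi_{0,p}(\tr(Y(k-1))/q)$, for some $Y\in\mathfrak g(\bZ_p)$ with $Y\equiv X\bmod p$. Since the roots take unit values on $X_0$, the element $X$ is conjugate to $X_0$ under the lower unipotent subgroup of $G(\bZ_p)$. By Hensel's lemma, after conjugating in $G(\bZ_p)$ we may assume that $Y$ is diagonal and $Y\equiv X_0\bmod p$.

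Now $T(\bZ_p)$ preserves the eigenspace of this character of $K(\sqrt q)$. We obtain a vector on which $T(\bZ_p)K(\sqrt q)$ acts by a character that is trivial on the upper and lower unipotent parts. Let $\chi_0$ be its restriction to $T(\bZ_p)$. If $H_\gamma$ is the derivative of $\gamma^\vee$, then $\tr(X_0H_\gamma)$ is $2\gamma(X_0)$ or $6\gamma(X_0)$, a unit. So every $\chi_0\circ\gamma^\vee$ has conductor $q$. Our character of $T(\bZ_p)K(\sqrt q)$ is therefore the one that A. Roche attaches to $\chi_0$. By \cite[Theorem 7.7]{Ro}, which applies for $p\ge7$, an irreducible representation containing it is a subquotient of a principal series induced from an extension of $\chi_0$.
\end{proof}

Let $\cV_q$ be the space of $\varphi\in L^2(G(\bQ)\backslash G(\bA))$ which are fixed by every $G(\bZ_\ell)$, transform under $J$ by $\varrho$, and are images of $v$ under $G(\bR)$-maps $\sigma\to L^2(G(\bQ)\backslash G(\bA))$. It is finite-dimensional. Since $\sigma$ is tempered, it consists of cusp forms \cite{Wa1}. We let $\cV_q(\pi)$ be its intersection with the $\pi$-isotypic subspace. This completes the definition \eqref{weight}. Every $\pi\in\cF_q$ is globally generic.

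\subsection{The Functional Equation}
Let $\fs_\ell(\pi)\in G_2(\bC)\subset\mathrm{GL}_7(\bC)$ be the Satake parameter of $\pi\in\cF_q$. Put
\begin{equation}
L^p(s,\pi)=\prod_{\ell\ne p}\det(1-\fs_\ell(\pi)\ell^{-s})^{-1},\qquad L(s,\pi)=(1-p^{-s})^{-1}L^p(s,\pi).
\end{equation}
With $\Gamma_\bR(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\bC(s)=2(2\pi)^{-s}\Gamma(s)$, we set
\begin{equation}
\cG(s)=(1-p^{-1/2-s})^{-1}\,\Gamma_\bR(s+\tfrac32)\prod_{i=1}^3\Gamma_\bC(s+\tfrac12+k_i).
\end{equation}
This function depends on neither $\pi$ nor $q$.

\begin{lemma}\label{FE}
For $\pi\in\cF_q$, the product $L^p(s,\pi)$ converges absolutely for $\Re s>1$. The function $q^{3s}\cG(s)L^p(\frac12+s,\pi)$ is entire, even, and bounded in vertical strips.
\end{lemma}

\begin{proof}
We use the transfer to $\mathrm{GL}_7$ in the form given in \cite[\S1]{HKT}, which builds on \cite{GRS,CKPSS}. The theta lift of $\pi$ to $\mathrm{PGSp}_6$ is cuspidal and globally generic. Its restriction to $\mathrm{Sp}_6$ transfers to an isobaric sum $\Pi$ of self-dual cuspidal representations, of total degree 7. The Satake parameter of $\Pi_\ell$ is $\fs_\ell(\pi)$. The parameter of $\Pi_\infty$ is the discrete $\mathrm{SO}_7(\bC)$-valued parameter with infinitesimal character $(k_3,k_2,k_1)$. It is the sum of the sign character and the three representations induced from $(z/\bar z)^{k_i}$. It does not contain the trivial character, so the completed $L$-function of $\Pi$ is entire and bounded in strips. Its root number is $i\prod_j i^{2k_j+1}=1$, as $k_1+k_2+k_3=2k_3$.

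At $p$ we apply the results of W. T. Gan and G. Savin (\cite{GS1}, \cite[\S2]{GS2}). If $\pi_p$ is a subquotient of the principal series induced from $\chi$, then its transfer has cuspidal support $\{1,\chi_1^{\pm1},\chi_2^{\pm1},\chi_3^{\pm1}\}$. Here the $\chi_i$ are the compositions of $\chi$ with three short coroots of sum zero. By Lemma \ref{local} they have conductor $q$. So $\Pi_p$ has $L$-factor $(1-p^{-s})^{-1}$, conductor $q^6$ and root number $\chi_1\chi_2\chi_3(-1)=1$. The lemma is now the functional equation of $\Pi$.
\end{proof}

\subsection{Relations in the Hecke Algebra}
For a dominant coweight $\lambda$ of $G$, let $\chi_\lambda$ be the irreducible character of $G_2(\bC)$ with highest weight $\lambda$. Its values at $\fs_\ell(\pi)$ are real, because $\pi_\ell$ is unitary and $-1$ lies in the Weyl group. The 7-dimensional representation has highest weight $\theta^\vee$. For $p\nmid m$ put
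\begin{equation}
A_\pi(m)=\prod_{\ell^k\|m}\chi_{k\theta^\vee}(\fs_\ell(\pi)).
\end{equation}
Harmonic polynomials of a given degree in seven variables are irreducible under $G_2(\bC)$. This gives the identity underlying \cite{Gi},
\begin{equation}\label{dirichlet}
L^p(s,\pi)=\zeta^p(2s)\sum_{p\nmid m}\frac{A_\pi(m)}{m^s},\qquad \zeta^p(s)=(1-p^{-s})\zeta(s).
\end{equation}
Write $t(m)=t_S(m)t^S(m)$ for the components in and outside $S=\{p,\infty\}$. By the Casselman--Shalika formula \cite{CS},
\begin{equation}\label{CS}
W_\varphi(t^S(m))=m^{-3}A_\pi(m)W_\varphi(1),\qquad\varphi\in\cV_q(\pi).
\end{equation}

Let $p\nmid h$. A \emph{twist of level $h$} is a function $H=\prod_{\ell\mid h}H_\ell(\fs_\ell)$ with two properties. Each $H_\ell$ is a linear combination of characters $\chi_\lambda$ with $\langle2\alpha+\beta,\lambda\rangle\le\ord_\ell h$, and $|H|\le h^{10}$ when all $\fs_\ell$ lie in the compact form of $G_2$. The product of twists of levels $h$ and $h'$ has level $hh'$. Examples of level $h$ are $A_\pi(h)$, the $h$-th coefficient $\mu_\pi(h)$ of $1/L^p(s,\pi)$, and $\tr(\fs_\ell^k)$ when $h=\ell^k$.

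Let $f_H$ be the spherical Hecke function outside $S$ with Satake transform $H$. Since $2\alpha+\beta$ is the highest weight of $G\subset\mathrm{GL}_7$, the function $f_H$ is supported on matrices with entries in $h^{-1}\bZ_\ell$ for all $\ell$. The Plancherel formula gives $\|f_H\|_\infty\le\|f_H\|_2\le h^{10}$. In particular $|H(\pi)|\le\|f_H\|_1\ll h^{O(1)}$.

For a function $F$ of the Satake parameters we write $\Eq[F]=\sum_{\pi\in\cF_q}\omega_\pi F(\pi)$. We write $\EST[F]$ for its mean when the $\fs_\ell$ are independent and Haar distributed in the compact form of $G_2$.

\section{The Petersson Formula}\label{sec3}

We first show that, in a long range, the only off-diagonal terms come from the reflection $s_\theta$. We need to know little about them beyond their periodicity.

\begin{lemma}\label{petersson}
Let $0<\delta<1/2$ and $R=q^\delta$. Let $H$ be a twist of level $h$, and let $m,n$ be prime to $p$ with $mnh\le q^{8-2\delta}$. Then, up to a negligible error,
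\begin{equation}\label{PF}
\Eq[HA(m)A(n)]=\EST[HA(m)A(n)]+\frac1{(mn)^3}\sum_{0\ne j\in\bZ}K_j(m,n)\,\Omega\Big(\frac{c_j}{mn}\Big),\qquad c_j=\frac{q^6j}{ph}.
\end{equation}
The function $K_j$ depends on $q$ and $H$, has period $q|j|$ in each variable, and satisfies $K_j\ll(q|j|)^{O(1)}$. The function $\Omega$ is smooth on $\bR^\times$, vanishes for $|c|>R$, and satisfies
\begin{equation}\label{omega}
\Big(c\frac d{dc}\Big)^k\Omega(c)\ll_kR^{O(1)}\Big(\frac R{|c|}\Big)^{k+O(1)},\qquad k\ge0 .
\end{equation}
In particular, the sum over $j$ is empty if $mnh\le q^{6-2\delta}$.
\end{lemma}

\begin{proof}
Let $f=f_\infty\otimes f_p\otimes f_H$, where
\[
f_\infty(g)=d_\sigma\overline{\langle\sigma(g)v,v\rangle},\qquad f_p=\vol(J)^{-1}\,\overline\varrho\,1_J,
\]
and $d_\sigma$ is the formal degree. Then $f$ acts on $L^2(G(\bQ)\backslash G(\bA))$ as the orthogonal projection onto $\cV_q$, followed by multiplication by $H(\pi)$ on $\cV_q(\pi)$. We take Whittaker coefficients of its kernel in both variables. By \eqref{CS},
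\begin{multline}\label{kernel}
\sum_\pi H(\pi)A_\pi(m)A_\pi(n)\sum_{\varphi\in B_\pi}|W_\varphi(1)|^2\\
=(mn)^3\iint_{(U(\bQ)\backslash U(\bA))^2}\sum_{\gamma\in G(\bQ)}f\big(t^S(m)^{-1}u^{-1}\gamma u't^S(n)\big)\overline{\psi(u)}\psi(u')\,du\,du'.
\end{multline}

We replace $f_\infty(g)$ by $f_\infty(g)\phi(\|g\|/R)$, where $\phi$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. To estimate the change, take $u,u'$ in a fixed compact subset of $U(\bR)U(\hat\bZ)$. The entries of any contributing $\gamma$ then have denominators dividing $mnhq^6\le q^{14}$. There are $O((q^{14}Y)^{49})$ such matrices with $\|\gamma\|\le Y$. By \eqref{decay} the change is $O(q^{O(1)}R^{49-B})$, which is negligible. From now on $f_\infty$ denotes the truncated function.

Next we split the sum over $\gamma$ into double cosets $U(\bQ)\gamma U(\bQ)$, with $\gamma$ normalizing $T$. A double coset contributes only if $\psi(\gamma u\gamma^{-1})=\psi(u)$ on the adelic points of $U\cap\gamma^{-1}U\gamma$. So the Weyl element of $\gamma$ must send each simple root to a negative root or to a simple root. As $\alpha$ and $\beta$ have different lengths, in the second case it fixes the root, and $\gamma$ centralizes the root group. Three possibilities remain:
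\begin{enumerate}
\item[(a)] $\gamma=1$;
\item[(b)] $\gamma$ lies over $-1$ or $s_{2\alpha+\beta}$;
\item[(c)] $\gamma=w(c)$ with $c\in\bQ^\times$.
\end{enumerate}

\emph{Case (a).} This term unfolds to $(mn)^3\int_{U(\bA)}f(t^S(m)^{-1}ut^S(n))\psi(u)\,du$. The places in $S$ contribute
\[
\cN=\frac{\vol(U\cap J)}{\vol(J)}\int_{U(\bR)}f_\infty(u)\psi(u)\,du .
\]
By \eqref{generic}, $q^{-O(1)}\ll|\cN|\ll q^{O(1)}$. At a prime $\ell$, let $f_\ell$ be the component of $f_H$, and let $\delta_B$ be the modular character of the Borel subgroup. The spherical Whittaker function with parameter $\fs$ takes the value $\delta_B^{1/2}(\ell^\lambda)\chi_\lambda(\fs)$ at $\ell^\lambda$, and $f_\ell$ acts on it by $H_\ell(\fs)$. In Iwasawa coordinates this says that
\[
H_\ell\,\chi_\lambda=\sum_{\nu\text{ dominant}}\chi_\nu\,\delta_B^{-1/2}(\ell^{\lambda+\nu})\int_{U(\bQ_\ell)}f_\ell(\ell^{-\lambda}u\ell^\nu)\psi(u)\,du .
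\]
By orthonormality of characters, the contribution of (a) is $\cN\,\EST[HA(m)A(n)]$.

In the other cases we unfold and replace $u$ by $u^{-1}$. We then conjugate $u$ by $t(m)$ and $u'$ by $t(n)$, and replace $\gamma$ by $t(m)\gamma t(n)^{-1}$. This preserves the adelic measures and, by \eqref{homog}, each of the cases (b) and (c). The integrand becomes
\begin{equation}\label{integrand}
f\big(t_S(m)\,g\,t_S(n)^{-1}\big)\psi_m(u)\psi_n(u'),\qquad g=u\gamma u',
\end{equation}
where $\psi_m(u)=\psi_0(x_\alpha(u)+mx_\beta(u))$. Since $m$ and $n$ are units at $p$, Lemma \ref{local} shows that on the support of \eqref{integrand} the finite part of $g$ satisfies
\begin{equation}\label{divis}
g_{71}\in\frac{q^8}{p^2h}\hat\bZ,\qquad g_{61}\in\frac{q^6}{ph}\hat\bZ,\qquad g_{51},\,g_{73}\in\frac{q^5}{ph}\hat\bZ .
\end{equation}

\emph{Case (b).} Both Weyl elements send $2\alpha+\beta$ to its negative. Hence $g_{71}=\gamma_{71}$ is a non-zero rational number, and $|\gamma_{71}|\ge q^8/(p^2h)$ by \eqref{divis}. The support of $f_\infty$ gives $|\gamma_{71}|\le Rmn\le q^{8-\delta}/h$. So there are no such terms for large $q$.

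\emph{Case (c).} The unfolded integral runs over $(u,u')\in U(\bA)\times N(\bA)$. The first column of $g=uw(c)u'$ is $\pm c$ times the sixth column of $u$. Its last row is $\pm c$ times the second row of $u'$. Therefore
\begin{equation}\label{entries}
g_{71}=0,\qquad g_{61},g_{72}=\pm c,\qquad g_{51}=\pm c\,x_\beta(u),\qquad g_{73}=\pm c\,x_\beta(u').
\end{equation}
By the Bruhat decomposition, $(u,c,u')\mapsto g$ is an isomorphism onto the subvariety of $G$ given by $g_{71}=0$ and $g_{72}=\pm g_{61}\ne0$, with a fixed sign. This subvariety is closed in the affine variety $\{g_{61}\ne0\}$. So the coordinates of $u$ and $u'$ are fixed polynomials over $\bQ$ in $c^{-1}$ and the entries of $g$.

From \eqref{divis} and \eqref{entries} we get $c=c_j$ for an integer $j\neq0$, and at the finite places
\begin{equation}\label{denom}
x_\beta(u),\ x_\beta(u')\in(qj)^{-1}\hat\bZ .
\end{equation}
Define $K_j(m,n)$ to be $\cN^{-1}$ times the integral of \eqref{integrand} over the finite adeles, with $\gamma=w(c_j)$. By \eqref{denom}, the two characters depend only on $m,n$ modulo $q|j|$. The factor $f_p$ depends only on $m,n$ modulo $q$, because $\varrho$ is trivial on $T\cap K(q)$. This proves the periodicity. The coordinates of $u$ and $u'$ have a common denominator $\ll(q|j|)^{O(1)}$, and estimating trivially gives the bound for $K_j$.

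At the real place we undo the conjugations. By \eqref{homog} the integral equals $(mn)^{-6}\Omega(c_j/mn)$, where
\[
\Omega(c)=\int_{U(\bR)}\int_{N(\bR)}f_\infty(uw(c)u')\psi(u)\psi(u')\,du'\,du .
\]
By \eqref{entries}, the integrand vanishes unless $|c|\le R$ and $|x_\beta(u)|\le R/|c|$. Its support has volume $\ll R^{O(1)}(R/|c|)^{O(1)}$. Moreover
\[
\Omega(c/x)=x^6\iint f_\infty(t(x)uw(c)u')\,e^{2\pi i(x_\alpha(u)+xx_\beta(u))}\psi(u')\,du'\,du .
\]
The derivatives of $x\mapsto f_\infty(t(x)g)$ at $x=1$ are bounded uniformly in $g$ and $R$. Differentiating at $x=1$ therefore gives \eqref{omega}.

Finally, the case $m=n=h=1$, $H=1$ shows that the denominator in \eqref{weight} equals $\cN$ up to a negligible error. Dividing \eqref{kernel} by it, we obtain \eqref{PF}.
\end{proof}

We now sum \eqref{PF} against smooth weights. Let $V$ be a smooth function on $(0,\infty)$ with
\begin{equation}\label{Vbound}
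x^kV^{(k)}(x)\ll_{k,B}(1+x)^{-B}\qquad\text{for all }k,B\ge0,
\end{equation}
and put
\begin{equation}\label{theta}
\Theta_\pi(r)=\sum_{p\nmid m}\frac{A_\pi(m)}{\sqrt m}\,V\Big(\frac m{q^3e^r}\Big).
\end{equation}
Since $A_\pi(m)\ll m^{O(1)}$, we have the trivial bound
\begin{equation}\label{trivial}
\Theta^{(k)}_\pi(r)\ll_k q^{O(1)}e^{2r},\qquad r\le1 .
\end{equation}
It also holds when the $\fs_\ell$ are arbitrary elements of the compact group.

\begin{lemma}\label{product}
Let $0<\delta<1/2$, and let $H$ be a twist of level $h\le q^{2-4\delta}$. There is a smooth function $Z$, with $Z(r),Z'(r)\ll q^{O(1)}e^{2r}$ for $r\le2$, such that for $r,r'\le1$
\begin{align}
\Eq[H\Theta(r)]&=\EST[H\Theta(r)]+O(q^{-A}e^r),\label{one}\\
\Eq[H\Theta(r)\Theta(r')]&=\EST[H\Theta(r)\Theta(r')]+Z(r+r')+O(q^{-A}e^{r+r'}).\label{two}
\end{align}
Here $A$ is arbitrary, and $\sigma$ is sufficiently regular in terms of $A$ and $\delta$.
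\end{lemma}

\begin{proof}
Extend $K_j(m,n)$ by zero to $p\mid mn$. It still has period $q|j|$. Let $\kappa_j$ be its mean value over both variables, and put
\begin{equation}\label{Zdef}
z(x)=x^{-5/2}\sum_{j\ne0}\kappa_j\,\Omega\Big(\frac{c_j}x\Big),\qquad
Z(r)=\int_0^\infty\!\!\int_0^\infty V\Big(\frac x{q^3e^r}\Big)V\Big(\frac y{q^3}\Big)z(xy)\frac{dx\,dy}{xy}.
\end{equation}
By Lemma \ref{petersson}, $z(x)$ vanishes for $x<1$ and is $\ll(qx)^{O(1)}$. With \eqref{Vbound} this gives the bounds for $Z$ and $Z'$. It suffices to prove \eqref{one} and \eqref{two} with negligible errors. The factors $e^r$ and $e^{r+r'}$ then follow on taking the geometric mean with the trivial bounds.

Let $Y=q^{3+\delta}$ and $V_r(x)=V(x/(q^3e^r))\phi(x/Y)$, with $\phi$ as in the previous proof. Replacing the weight in \eqref{theta} by $V_r$ causes a negligible error. Since $Yh\le q^{6-2\delta}$, Lemma \ref{petersson} gives \eqref{one}.

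Since $Y^2h\le q^{8-2\delta}$, the same lemma applies to \eqref{two}. The off-diagonal part is
\[
\sum_{0<|j|\le q^2}\ \sum_{m,n}K_j(m,n)F_j(m,n),\qquad F_j(x,y)=(xy)^{-7/2}\,V_r(x)V_{r'}(y)\,\Omega\Big(\frac{c_j}{xy}\Big).
\]
The function $F_j$ is smooth, and is supported in the compact set where $x,y\le Y$ and $Rxy\ge|c_j|$. By \eqref{omega} and \eqref{Vbound}, each derivative in $x$ costs at most a constant times
\[
\frac1x\cdot\frac{Rxy}{|c_j|}\le\frac{RYph}{q^6|j|}\le\frac{p\,q^{-2\delta}}{q|j|},
\]
and the same holds in $y$. We apply Poisson summation to $m$ and $n$ in residue classes modulo $q|j|$. By repeated partial integration the non-zero frequencies are negligible. The zero frequency contributes
\[
\sum_j\kappa_j\iint F_j(x,y)\,dx\,dy=\iint V_r(x)V_{r'}(y)z(xy)\frac{dx\,dy}{xy}.
\]
We remove the cutoffs $\phi$ at a negligible cost. The substitution $(x,y)\mapsto(xe^{-r'},ye^{r'})$ turns the result into $Z(r+r')$.
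\end{proof}

\section{Proof of Main Theorems}\label{sec4}

\subsection{The Twisted Moments}
Put
\begin{equation}
E(s)=e^{s^2}\frac{\cG(0)}{\cG(-s)},\qquad \xi_\pi(s)=q^{3s}E(s)L^p(\tfrac12+s,\pi).
\end{equation}
The function $E$ is entire, decays rapidly in vertical strips, and has $E(0)=1$. The function $\xi_\pi$ is the completed $L$-function of Lemma \ref{FE} multiplied by the even entire function $e^{s^2}\cG(0)/(\cG(s)\cG(-s))$. So $\xi_\pi$ is even, entire and rapidly decaying in vertical strips, and $\xi_\pi(0)=L^p(\frac12,\pi)$.

\begin{lemma}\label{twisted}
Let $0<\delta<1/2$, and let $H$ be a twist of level $h\le q^{2-4\delta}$. Up to negligible errors,
\begin{align}
\Eq\big[HL^p(\tfrac12)\big]&=\frac2{2\pi i}\int_{(2)}\EST[H\xi(s)]\,\frac{ds}s,\label{first}\\
\Eq\big[HL^p(\tfrac12)^2\big]&=\frac4{(2\pi i)^2}\int_{(2)}\int_{(2)}\EST[H\xi(s)\xi(s')]\,\frac{s'^2-s^2}{s\,s'^3}\,ds\,ds'.\label{second}
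\end{align}
\end{lemma}

\begin{proof}
Let $V_0$ be the inverse Mellin transform of $E$. It decays faster than any power at $0$ and at $\infty$, together with its derivatives. So $V(x)=\sum_{p\nmid n}n^{-1}V_0(xn^2)$ satisfies \eqref{Vbound}. With this choice, \eqref{dirichlet} gives
\begin{equation}\label{mellin}
\Theta_\pi(r)=\frac1{2\pi i}\int_{(2)}\xi_\pi(s)e^{rs}\,ds .
\end{equation}
For $\pi\in\cF_q$ we may move the contour to $\Re s=0$. Since $\xi_\pi$ is even, Fourier inversion yields
\begin{equation}\label{even}
\Theta_\pi(r)=\Theta_\pi(-r),\qquad L^p(\tfrac12,\pi)=2\int_{-\infty}^0\Theta_\pi(r)\,dr .
\end{equation}
Integrating \eqref{one} over $r\le0$ proves \eqref{first}.

For the second moment, write $\cD(s,s')=\EST[H\xi(s)\xi(s')]$ and
\begin{equation}\label{D}
D(r,r')=\EST[H\Theta(r)\Theta(r')]=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}\cD(s,s')e^{rs+r's'}\,ds\,ds'.
\end{equation}
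By \eqref{even}, the left side of \eqref{two} is even in $r$ on $[-1,1]$. Comparing its values at $r=\pm\tau$, where $0<\tau\le1$, we find
\[
Z(r'+\tau)-Z(r'-\tau)=D(-\tau,r')-D(\tau,r')+O(q^{-A}e^{r'}).
\]
Let $r\le0$. We integrate over $r'\le r$ and divide by $2\tau$ to get
\[
\frac1{2\tau}\int_{r-\tau}^{r+\tau}Z(x)\,dx=-\int_{-\infty}^r\frac{D(\tau,r')-D(-\tau,r')}{2\tau}\,dr'+O(\tau^{-1}q^{-A}e^r).
\]
Take $\tau=q^{-A/2}$ and apply Taylor's formula on both sides, using \eqref{trivial} and the bound for $Z'$. Up to an error $O(q^{O(1)-A/2}e^r)$, we obtain
\begin{equation}\label{Zformula}
Z(r)=-\int_{-\infty}^r(\partial_1D)(0,r')\,dr'=-\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}\cD(s,s')\frac s{s'}e^{rs'}\,ds\,ds',
\end{equation}
where $\partial_1$ is the derivative in the first variable. Thus the off-diagonal term is determined by the diagonal.

By \eqref{even}, the left side of \eqref{second} is four times the integral of \eqref{two} over $r,r'\le0$. In this integral, \eqref{D} produces the kernel $1/(ss')$ and \eqref{Zformula} produces the kernel $-s/s'^3$. Their sum is the kernel in \eqref{second}.
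\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Put $\cL=3\log q$. Fix $0<\Delta<1/3$ and a real function $P\in C_c^\infty((-\infty,\Delta))$. Our mollifier is
\begin{equation}
M(\pi)=\sum_{p\nmid h}\frac{\mu_\pi(h)}{\sqrt h}P\Big(\frac{\log h}{\cL}\Big).
\end{equation}
We claim that, if $\sigma$ is sufficiently regular in terms of $\Delta$,
\begin{align}
\Eq\big[ML^p(\tfrac12)\big]&=P(0)-P'(0)+o(1),\label{M1}\\
\Eq\big[M^2L^p(\tfrac12)^2\big]&=(P(0)-P'(0))^2+\frac13\int_0^\infty P''(x)^2\,dx+o(1).\label{M2}
\end{align}

The twists $\mu_\pi(h)\mu_\pi(h')$ occurring in $M^2$ have level at most $q^{6\Delta}$, and $6\Delta<2$. So Lemma \ref{twisted} applies term by term. We evaluate the main terms through ratios of $L$-functions, as in \cite{CSn}. The function $\tilde P(z)=\int P(x)e^{zx}dx$ is entire and decays rapidly in vertical strips, and
\[
P(x)=\frac1{2\pi i}\int\tilde P(z)e^{-zx}\,dz
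\]
along any vertical line. Write $a=z/\cL$ and $b=z'/\cL$. For large real parts, the left side of \eqref{M2} is, up to a negligible error,
\begin{equation}\label{fourfold}
\frac4{(2\pi i)^4}\iiiint e^{\cL(s+s')}E(s)E(s')\,\mathcal R(s,s',a,b)\,\frac{s'^2-s^2}{s\,s'^3}\,\tilde P(z)\tilde P(z')\,ds\,ds'\,dz\,dz',
\end{equation}
where
\[
\mathcal R(s,s',a,b)=\EST\left[\frac{L^p(\frac12+s)L^p(\frac12+s')}{L^p(\frac12+a)L^p(\frac12+b)}\right].
\]

This is an Euler product. The 7-dimensional representation and its exterior square have no invariants, while its symmetric square has one. Expanding each local factor to second order, we find
\begin{equation}\label{ratio}
\mathcal R=\frac{\zeta^p(1+2s)\zeta^p(1+2s')\zeta^p(1+s+s')\zeta^p(1+a+b)}{\zeta^p(1+s+a)\zeta^p(1+s+b)\zeta^p(1+s'+a)\zeta^p(1+s'+b)}\,\mathcal A(s,s',a,b).
\end{equation}
The local factors of $\mathcal A$ are $1+O(\ell^{-6/5})$ when all real parts exceed $-1/10$, so $\mathcal A$ is holomorphic and bounded there. For $a=s$ and $b=s'$, both $\mathcal R$ and the quotient of zeta functions equal $1$. Hence $\mathcal A(0,0,0,0)=1$.

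Move the contours to $\Re s=\Re s'=1/\cL$ and $\Re z=\Re z'=1$. At a cost of $o(1)$ we restrict to $|\Im s|,|\Im s'|\le\cL$ and $|\Im z|,|\Im z'|\le\cL^{1/2}$. Now shift $s$, and afterwards $s'$, to real part $-c_0/\log\cL$, where $c_0>0$ is small. By the classical zero-free region, the reciprocals of the zeta functions in the denominator of \eqref{ratio} stay holomorphic and are $\ll\cL^{O(1)}$. The pole of $\zeta^p(1+s+s')$ is cancelled by $s'^2-s^2$. So we cross only the poles at $s=0$ and $s'=0$, and the new contours contribute $o(1)$.

We compute the double residue on the circles $s=w/\cL$, $s'=w'/\cL$ with $|w|=|w'|=1$, using $x\zeta^p(1+x)=(1-p^{-1})(1+O(|x|))$. With
\[
g(w)=e^w(w+z)(w+z')=\sum_{k\ge0}g_kw^k,
\]
the factor multiplying $\tilde P(z)\tilde P(z')$ becomes
\begin{equation}\label{residue}
\frac1{z+z'}\Res_{w=0}\Res_{w'=0}\frac{g(w)g(w')(w'-w)}{w^2w'^4}
=\frac{g_1g_2-g_0g_3}{z+z'}=(1+z)(1+z')+\frac{z^2z'^2}{3(z+z')},
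\end{equation}
up to an error $O(\cL^{-1}(|z|+|z'|)^{O(1)})$. We extend the integrals in $z,z'$ to the full lines and write $(z+z')^{-1}=\int_0^\infty e^{-(z+z')x}dx$. This gives \eqref{M2}.

For the first moment, $\EST[L^p(\frac12+s)/L^p(\frac12+a)]$ is $\zeta^p(1+2s)/\zeta^p(1+s+a)$ times a holomorphic factor equal to $1$ at the origin. The same contour shift in \eqref{first} leads to $\Res_{w=0}e^w(w+z)/w^2=1+z$. This gives \eqref{M1}.

Partial integration shows that $P(0)-P'(0)=\int_0^\infty(1+x)P''(x)\,dx$. We choose $P$ so that $P''$ approximates $(1+x)1_{[0,\Delta]}$ in $L^2(0,\infty)$. With $I=((1+\Delta)^3-1)/3$, the main terms of \eqref{M1} and \eqref{M2} then approach $I$ and $I^2+I/3$. Both $M(\pi)$ and $L^p(\frac12,\pi)$ are real, so Cauchy's inequality gives
\[
\liminf_{q\to\infty}\sum_{L(1/2,\pi)\ne0}\omega_\pi\ge\frac{I^2}{I^2+I/3}=1-\frac1{(1+\Delta)^3}.
\]
The right side tends to $37/64$ as $\Delta\to1/3$. \qed

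\subsection{Proof of Theorem \ref{thm2}}
Take $H=1$ in Lemma \ref{twisted}. By \eqref{dirichlet} and orthonormality of characters,
\begin{align*}
\EST[\xi(s)]&=q^{3s}E(s)\zeta^p(1+2s),\\
\EST[\xi(s)\xi(s')]&=q^{3(s+s')}E(s)E(s')\zeta^p(1+2s)\zeta^p(1+2s')\zeta^p(1+s+s').
\end{align*}
The integrands in \eqref{first} and \eqref{second} have poles only at $s=0$ and $s'=0$. We shift the contours far to the left, one at a time. Up to $O(q^{-A})$, only the residues at the origin remain, and these are polynomials in $\cL=3\log q$. Their leading terms are $(1-p^{-1})\cL$ and
\[
(1-p^{-1})^3\Res_{s=0}\Res_{s'=0}\frac{e^{\cL(s+s')}(s'-s)}{s^2s'^4}=(1-p^{-1})^3\frac{\cL^3}3 .
\]
It remains to restore the Euler factor $(1-p^{-1/2})^{-1}$. \qed

\subsection{Proof of Theorem \ref{thm3}}
The gamma factor and the Euler factor at $p$ are fixed. So the explicit formula \cite[Theorem 5.12]{IK} gives, uniformly in $\pi\in\cF_q$,
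\[
\sum_{\gamma_\pi}\Phi\Big(\frac{\gamma_\pi}{2\pi}\log q^6\Big)=\hat\Phi(0)-\frac2{\log q^6}\sum_{\ell\ne p}\sum_{k\ge1}\tr(\fs_\ell(\pi)^k)\frac{\log\ell}{\ell^{k/2}}\hat\Phi\Big(\frac{k\log\ell}{\log q^6}\Big)+O\Big(\frac1{\log q}\Big).
\]
Only terms with $\ell^k\le q^{6-2\delta}$ occur, for some $\delta>0$. By Lemma \ref{petersson} with $m=n=1$, we may replace $\Eq[\tr(\fs_\ell^k)]$ by $\EST[\tr(\fs_\ell^k)]$. The latter is $0$ for $k=1$, is $1$ for $k=2$, and is at most $7$ in absolute value for all $k$. The terms with $k\ge3$ contribute $O(1/\log q)$. By the prime number theorem, the terms with $k=2$ contribute $-\Phi(0)/2+o(1)$. \qed

\section{Further Applications to Non-vanishing}\label{sec5}

\subsection{Proof of Corollary \ref{cor}}
For (1) we bound a single weight by amplification, in the manner of \cite{DFI}. The irreducible characters of $G_2(\bC)$ of degrees $7$, $14$ and $27$ satisfy
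\[
\chi_{(7)}^2=1+\chi_{(7)}+\chi_{(14)}+\chi_{(27)} .
\]
So at each point one of them has absolute value at least $1/4$. Fix $\pi_0\in\cF_q$. For every $\ell\le q^{3/2-\delta}$, choose $H_\ell$ among these characters and their negatives so that $H_\ell(\pi_0)\ge1/4$. Each $H_\ell$ is a twist of level $\ell^2$. If $n_0$ is the number of these primes, then Lemma \ref{petersson} gives
\[
\omega_{\pi_0}\frac{n_0^2}{16}\le\Eq\Big[\Big(\sum_\ell H_\ell\Big)^2\Big]=n_0+o(1).
\]
Hence $\omega_{\pi_0}\ll q^{-3/2+\delta}\log q$. Taking $\delta<\ve$ and applying Theorem \ref{thm1} proves (1).

For (2) we use the positivity argument of \cite{ILS}. By Lemma \ref{FE}, the order of vanishing at $s=1/2$ is even. Suppose that $\Phi\ge0$ and $\Phi(0)=1$. If all $\gamma_\pi$ are real, Theorem \ref{thm3} gives
\[
2\limsup_{q\to\infty}\sum_{L(1/2,\pi)=0}\omega_\pi\le\hat\Phi(0)-\frac12 .
\]
Approximating $(\sin(\pi x)/\pi x)^2$ by admissible non-negative functions, we can make $\hat\Phi(0)$ as close to $1$ as we wish. \qed

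\subsection{Further Discussion}
Two steps limit the twists to level $q^{2-\ve}$, and hence the mollifier to length $q^{1-\ve}$. Beyond this range the two Weyl elements in case (b) of Lemma \ref{petersson} are no longer excluded. At the same point, the non-zero frequencies in Lemma \ref{product} can no longer be discarded. A longer mollifier would therefore require information on the Kloosterman sums themselves.

The regularity of $\sigma$ serves only to make $\sigma$ integrable and to allow the truncation of its matrix coefficient. We have not computed how much regularity is needed. We have also not removed the harmonic weights, so the corresponding statement in natural density remains open.

\begin{thebibliography}{CFKRS05}

\bibitem[AB24]{AB} E. Assing and V. Blomer, \emph{The density conjecture for principal congruence subgroups}, Duke Math. J. 173 (2024).

\bibitem[Blo08]{Bl08} V. Blomer, \emph{On the central value of symmetric square $L$-functions}, Math. Z. 260 (2008).

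\bibitem[Blo19]{Bl19} V. Blomer, \emph{Spectral summation formula for $\mathrm{GSp}(4)$ and moments of spinor $L$-functions}, J. Eur. Math. Soc. 21 (2019).

\bibitem[BD26]{BD} V. Blomer and S. Das, \emph{Moments and joint nonvanishing of symplectic $L$-functions}, arXiv:2604.21195.

\bibitem[CLYY26]{CLYY} L. Cai, H. Liu, M. Yang and W. Yang, \emph{Stevens' approach to Kloosterman sums on split groups}, arXiv:2610.24399.

\bibitem[CS80]{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II: the Whittaker function}, Compositio Math. 41 (1980).

\bibitem[CKPS04]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).

\bibitem[CLM25]{CLM} F. Comtat, D. Lesesvre and S. H. Man, \emph{An effective version of the Kuznetsov trace formula for $\mathrm{GSp}(4)$}, arXiv:2502.17234.

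\bibitem[CFKRS05]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem[CS07]{CSn} J. B. Conrey and N. Snaith, \emph{Applications of the $L$-functions ratios conjectures}, Proc. London Math. Soc. 94 (2007).

\bibitem[DFI94]{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions II}, Invent. Math. 115 (1994).

\bibitem[GS23a]{GS1} W. T. Gan and G. Savin, \emph{Howe duality and dichotomy for exceptional theta correspondences}, Invent. Math. 232 (2023).

\bibitem[GS23b]{GS2} W. T. Gan and G. Savin, \emph{A theory of $\gamma$-factors for $G_2\times\mathrm{GL}_r$}, arXiv:2308.12561.

\bibitem[Gin93]{Gi} D. Ginzburg, \emph{On the standard $L$-function for $G_2$}, Duke Math. J. 69 (1993).

\bibitem[GRS97]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{A tower of theta correspondences for $G_2$}, Duke Math. J. 88 (1997).

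\bibitem[HKT23]{HKT} M. Harris, C. Khare and J. Thorne, \emph{A local Langlands parameterization for generic supercuspidal representations of $p$-adic $G_2$}, with an appendix by G. Savin, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023); arXiv:1909.05933.

\bibitem[HLX18]{HLX} B. Huang, S. Liu and Z. Xu, \emph{Mollification and non-vanishing of automorphic $L$-functions on $\mathrm{GL}(3)$}, Israel J. Math. 227 (2018).

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[ILS00]{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000).

\bibitem[IS00]{IS} H. Iwaniec and P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).

\bibitem[KS99]{KS} N. Katz and P. Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999).

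\bibitem[Kha10]{Kh} R. Khan, \emph{Non-vanishing of the symmetric square $L$-function at the central point}, Proc. London Math. Soc. 100 (2010).

\bibitem[KWY25]{KWY} H. Kim, S. Wakatsuki and T. Yamauchi, \emph{Central limit theorem for Hecke eigenvalues}, arXiv:2501.12704.

\bibitem[KST12]{KST} E. Kowalski, A. Saha and J. Tsimerman, \emph{Local spectral equidistribution for Siegel modular forms and applications}, Compos. Math. 148 (2012).

\bibitem[Mil77]{Mi} D. Mili\v ci\'c, \emph{Asymptotic behavior of matrix coefficients of the discrete series}, Duke Math. J. 44 (1977).

\bibitem[Roc98]{Ro} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).

\bibitem[Rod75]{Rod} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in Non-commutative Harmonic Analysis, Lecture Notes in Math. 466, Springer, 1975.

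\bibitem[ST16]{ST} S. W. Shin and N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, Invent. Math. 203 (2016).

\bibitem[Sou00]{So} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000).

\bibitem[TV72]{TV} P. Trombi and V. S. Varadarajan, \emph{Asymptotic behaviour of eigen functions on a semisimple Lie group: the discrete spectrum}, Acta Math. 129 (1972).

\bibitem[Wal84]{Wa1} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator Algebras and Group Representations II, Pitman, 1984.

\bibitem[Wal92]{Wa2} N. Wallach, \emph{Real Reductive Groups II}, Academic Press, 1992.

\end{thebibliography}

\end{document}
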